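\documentclass[a4paper,10pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Ambient bi-Lipschitz classification of surfaces]{Ambient bi-Lipschitz classification of semialgebraic surface germs in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{ambient bi-Lipschitz equivalence, surface singularities, semialgebraic sets}
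\subjclass[2020]{14P10; 14B05; 51F30}

\begin{abstract}
We give a finite complete invariant for germs of semialgebraic surfaces in $\R^3$, with arbitrary singularities, under bi-Lipschitz homeomorphisms of the ambient space, and we determine all its values. It follows that equivalent germs are semialgebraically equivalent and that equivalence is decidable. The same invariant classifies surfaces at infinity.
\end{abstract}

\maketitle

\section{Introduction}

A set is \emph{Lipschitz normally embedded} (LNE) if its inner and Euclidean distances are comparable. In 2023, Birbrair and Medeiros \cite{BM} determined how LNE surfaces with an isolated singularity sit in three-space. The basic case of their result reads as follows.

\begin{theorem}[Birbrair--Medeiros]
Let $(X,0)\subset(\R^3,0)$ be an LNE semialgebraic surface germ with isolated singularity whose link is a circle. Then a germ of bi-Lipschitz homeomorphism of $(\R^3,0)$ carries $X$ onto a horn $\{x^2+y^2=z^{2\beta},\ z\ge0\}$, with $\beta\ge1$ rational.
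\end{theorem}

The aim of this paper is to classify all semialgebraic surface germs in $\R^3$ under such homeomorphisms, with no hypothesis on the singularities or on the metric.

Surface germs give rise to three Lipschitz classification problems: inner, outer and ambient (see the survey \cite{BGsurvey}). The inner one was solved by Birbrair \cite{B}, and Fernandes and Sampaio \cite{FS} gave a global version. For work on the outer one, see \cite{BFGG,BGpairs}. Birbrair and Gabrielov \cite{BGambient} showed that the ambient problem does not reduce to the other two: already in $\R^3$ there are germs which are outer equivalent and ambient topologically equivalent, but not ambient bi-Lipschitz equivalent. In $\R^4$ the problem contains knot theory \cite{BBG,BDMS}. In $\R^3$ we know of no complete invariant beyond the case treated in \cite{BM}, which leaves out the cuspidal edge, the Whitney umbrella and pairs of tangent smooth sheets.

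We take our method from \cite{FS}. There a surface is cut into strips, each described by an exponent. The strips are parametrized compatibly along their sides and glued, and the remaining discrepancies are absorbed by isotopies of circles. We apply this procedure to the \emph{complement} of $X$ in the sphere of radius $t$. This gives ambient maps, because a homeomorphism of the sphere which is inner bi-Lipschitz on each piece is bi-Lipschitz.

The resulting invariant is the \emph{ambient Lipschitz code} (Definition \ref{def:code}). It is the link of $X$ drawn on the sphere, together with finitely many disjoint circles and some rational labels. The circles enclose the places where $X$ does not look like a family of parallel planes, and the labels record the sizes of these places and the gaps between neighbouring sheets. Theorem \ref{thm:main} says that two germs are ambient equivalent exactly when their codes agree, and lists the codes which occur. The homeomorphism is not assumed to be semialgebraic or to preserve spheres. Applications to algorithms, to cones, to LNE surfaces and to surfaces at infinity close the paper.

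Several other ideas are borrowed. The use of the link over the field of Puiseux series and the regular projection theorem are due to Valette \cite{Vlink,Vreg}. Our affine labels play the role of the width functions of the pizzas of \cite{BFGG}. The separation of scales is in the spirit of \cite{BNP}, and a tree of non-trivial balls, for a finer equivalence relation, appears in \cite{BWH}.

\section{Preliminaries}

A \textbf{surface} is a germ at $0$ of a closed semialgebraic subset of $\R^3$ of dimension at most $2$. We use \cite{BCR,vdD} for standard facts on semialgebraic sets.

\begin{definition}
Two surfaces $X,X'$ are \textbf{ambient equivalent} if $H(X)=X'$ for a germ of orientation preserving bi-Lipschitz homeomorphism $H$ of $(\R^3,0)$. They are \textbf{strongly equivalent} if, moreover, $H$ can be taken semialgebraic with $|H(x)|=|x|$.
\end{definition}

\subsection{Links}

Let $K$ be the real closed field of germs at $0^+$ of semialgebraic functions of $t$. A semialgebraic set or map over $K$ is a semialgebraic family of real sets or maps, considered for all small $t>0$. We write $a\lesssim b$ if $|a|\le C|b|$ for a real constant $C$; for functions, $C$ must not depend on the point. We write $a\approx b$ if $a\lesssim b\lesssim a$, and $a\ll b$ if $a/b\to0$. Every $a\in K$ satisfies $a\approx t^{\ord a}$ for a unique $\ord a\in\Q\cup\{\infty\}$, where $t^\infty=0$.

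A \textbf{lipeomorphism} is a semialgebraic homeomorphism over $K$ which distorts the lengths of paths by a factor bounded independently of $t$. A homeomorphism glued from finitely many lipeomorphisms is again one.

The \textbf{link} of $X$ is the set $Y\subset\Sp(K)$ given by $Y_t=\{u\in\Sp: tu\in X\}$. It is closed, of dimension at most $1$. The next lemma is the easy half of the correspondence in \cite{Vlink}.

\begin{lemma}\label{lem:sweep}
If an orientation preserving lipeomorphism $h$ of $\Sp(K)$ carries the link of $X$ onto the link of $X'$, then $X$ and $X'$ are strongly equivalent.
\end{lemma}

\begin{proof}
For small $t$ the map $(t,u)\mapsto h_t(u)$ is continuous \cite[Ch.~6]{vdD}, and it is $C^1$ on a dense open semialgebraic set. We claim that $|t\,\partial_th|\le1$ on this set for small $t$. Otherwise the inequality fails along a semialgebraic arc $(t,u(t))$. A bounded semialgebraic function $\varphi$ satisfies $t\varphi'(t)\to0$. Applying this to $u(t)$ and to $h_t(u(t))$, we get $t\,\partial_th\to0$ along the arc by the chain rule, a contradiction. Thus $H(tu)=t\,h_t(u)$ has bounded derivative and is Lipschitz. The same holds for $H^{-1}$.
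\end{proof}

\begin{theorem}[Valette \cite{Vreg}]\label{thm:valette}
Let $(Y_t)$ be a semialgebraic family of subsets of $\R^n$ with empty interior. There is a semialgebraic family of uniformly bi-Lipschitz homeomorphisms $h_t$ of $\R^n$ such that the angle between the last coordinate vector and the tangent spaces of $h_t(Y_t)$, at its smooth points, is bounded below by a positive constant.
\end{theorem}

We identify $\Sp(K)$ with $K^2\cup\{\infty\}$ by stereographic projection.

\begin{lemma}\label{lem:position}
Every surface is strongly equivalent to one whose link is a bounded subset of $K^2$, contained in the graphs of finitely many bounded semialgebraic $\frac12$-Lipschitz functions $f_j\colon K\to K$.
\end{lemma}

\begin{proof}
After a rotation, the pole $\infty$ is not a tangent direction of $X$, so $Y$ is bounded. Take $h$ from Theorem \ref{thm:valette}. We may assume that it preserves orientation and fixes $0$. The set $h(Y)$ is a finite union of points and of graphs with bounded slope over intervals. Extend these functions by constants, and contract the second coordinate by a real factor. Since $1+|h(u)|\approx1+|u|$, the map $h$ extends to a lipeomorphism of the sphere, and Lemma \ref{lem:sweep} applies.
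\end{proof}

We also need an elementary case of the preparation theorem \cite{LR}.

\begin{lemma}\label{lem:prep}
Let $g$ be a semialgebraic function on a closed interval $I\subset K$. There are a finite set $A\subset I$ and finitely many functions
$$m(x)=c\prod_k(|x-a_k|+b_k)^{e_k},\qquad a_k\in A,\quad b_k\ge0,\quad c>0,\quad e_k\in\Q,$$
such that, for each $x\in I\setminus A$ with $g(x)\neq0$, we have $g(x)\approx m(x)$ for one of them, with a uniform constant.
\end{lemma}

\begin{proof}
We have $\sum_ip_i(x)g(x)^i=0$ for some polynomials $p_i$, not all zero. The two largest terms are comparable, so $|g(x)|\approx|p_i(x)/p_j(x)|^{1/(j-i)}$ for some $i\ne j$. Factor the $p_i$ over $K(\sqrt{-1})$. If $z$ is a root and $a$ is the point of $I$ nearest to $z$, then $|x-z|\approx|x-a|+|a-z|$ on $I$. Let $A$ consist of these points $a$.
\end{proof}

In particular, if $g$ is continuous and nowhere zero on a subinterval where every $m$ varies by a bounded factor, then so does $g$.

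\subsection{Gluing of strips}

Let $0<w\lesssim\rho$ in $K$. A \textbf{rectangle} or a \textbf{ring} of size $\rho\times w$ is a surface lipeomorphic to $[0,\rho]\times[0,w]$ or to $(K/\rho\Z)\times[0,w]$, respectively. A \textbf{thick surface} of size $\rho$ is one lipeomorphic to $\rho\Pi$, where $\Pi$ is a compact connected real polyhedral surface of genus zero. The following lemma adapts the arguments of \cite[\S2.3 and \S3.1]{FS}.

\begin{lemma}\label{lem:glue}
\begin{enumerate}
\item[(a)] Let $f_1<\dots<f_k$ and $\tilde f_1<\dots<\tilde f_k$ be Lipschitz functions of $x$, in an interval or a box, with $f_{i+1}-f_i\approx\tilde f_{i+1}-\tilde f_i$. Consider the map which preserves $x$, sends each graph $y=f_i$ to $y=\tilde f_i$, is affine in $y$ between consecutive graphs, and is a translation in $y$ beyond the extreme ones. This map is bi-Lipschitz.
\item[(b)] Given two rectangles of the same size, compatible lipeomorphisms of one long side and of the two short sides extend to a lipeomorphism. The same holds for two rings and one boundary curve. Rectangles of the same size, glued along short sides into an orientable surface, form a rectangle or a ring.
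\item[(c)] Given two oriented thick surfaces of the same size, every orientation preserving lipeomorphism of their boundaries extends to a lipeomorphism. A connected planar surface glued from thick surfaces of size $\rho$ along boundary arcs or circles is thick, provided the endpoints of these arcs cut the boundaries into parts of length $\approx\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Between two graphs the map is $y\mapsto\tilde f_i+\lambda(y-f_i)$, where $\lambda\approx1$ is the ratio of the gaps. As $|\nabla\lambda|(f_{i+1}-f_i)\lesssim1$, its derivative is bounded, and so is that of its inverse.

(b) If $\varphi,\psi_0,\psi_1$ are the given increasing maps, use
$$(x,y)\mapsto\bigl(\varphi(x),\,(1-x/\rho)\psi_0(y)+(x/\rho)\psi_1(y)\bigr).$$
For rings use $(\varphi(x),y)$. The last assertion follows by reparametrizing the rectangles so that the gluing maps become the identity.

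(c) Choose an orientation preserving real PL homeomorphism $\Pi\to\Pi'$ inducing the given bijection of boundary curves. On each of these it differs from the given map by an increasing lipeomorphism $\kappa$ of $K/\rho\Z$. Lift $\kappa$ so that $|\kappa(x)-x|\lesssim\rho$. In a collar $(K/\rho\Z)\times[0,\rho]$, correct by
$$(x,s)\mapsto\bigl((1-s/\rho)\kappa(x)+(s/\rho)x,\ s\bigr).$$
For the last assertion, use this extension property to reparametrize the parts so that the endpoints are real vertices and the gluing maps are piecewise linear and real.
\end{proof}

\section{Links of semialgebraic surfaces in $\R^3$}

\subsection{Diagrams}

Consider an oriented $2$-sphere containing a compact polyhedron $Y$ of dimension at most $1$ and finitely many disjoint \textbf{circles}, which cross $Y$ transversally at regular points, called \textbf{crossings}. The circles cut the sphere into \textbf{regions}, and the crossings cut the circles into \textbf{arcs}. A circle without crossings counts as one arc.

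Each region has a \textbf{level} in $\Q_{\ge0}\cup\{\infty\}$. One region, the \textbf{root}, has level $0$, and the level increases strictly whenever we cross a circle away from the root. A region of level $\infty$ is a disc, in which $Y$ is the cone over the crossings; if there are none, $Y$ is one point or empty there. In a region of finite level, $Y$ is a properly embedded $1$-manifold. Its components are the \textbf{edges}, and the surfaces obtained by cutting the region along them are the \textbf{faces}.

\begin{definition}\label{def:diagram}
A \textbf{diagram} is such a configuration together with a rational number $q_F$ for each face $F$ and an affine function $q_\alpha$, with rational coefficients, for each arc $\alpha$, subject to the following conditions.
\begin{enumerate}
\item If a circle separates the levels $\nu^-<\nu^+$, then $q_\alpha(\nu)\ge\nu$ for $\nu^-<\nu<\nu^+$ and all its arcs $\alpha$. For at least one of them $q_\alpha$ is the identity.
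\item If $F$ is a face of level $\nu$, then $q_F\ge\nu$, and $q_F=q_\alpha(\nu)$ for every arc $\alpha$ on its boundary.
\item If $q_F>\nu$, then $F$ is a quadrilateral whose sides are alternately edges and arcs, or an annulus bounded by two closed edges. Such faces are called \textbf{thin}, and the others \textbf{thick}.
\end{enumerate}
An isomorphism of diagrams is an orientation preserving homeomorphism which respects $Y$, the circles, the levels and the labels $q$.
\end{definition}

A \textbf{bundle} is a maximal sequence of edges in which consecutive edges are the two sides of a thin face; it may consist of a single edge. A bundle cannot close up. Indeed, a cycle of quadrilaterals would give a circle violating (1), and a cycle of annuli would be a closed surface of Euler characteristic zero inside the sphere.

\subsection{Decompositions}

Squares in $K^2$ have sides parallel to the axes. Around a point $p$ we use the polar coordinates $u=p+r\sigma(\theta)$, where $\sigma$ parametrizes $\partial[-1,1]^2$ by $\theta\in K/\Z$ with constant speed. The metric is comparable to $dr^2+r^2d\theta^2$.

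Take a finite rooted tree with levels $\nu_v\in\Q_{\ge0}\cup\{\infty\}$, equal to $0$ at the root and strictly increasing away from it. For each vertex $v$ with parent $v^-$, take two squares $Q_v\subset Q_v^+$ with the same bounded centre $p_v$ and radii $\approx t^{\nu_v}$ and $\approx t^{\nu_{v^-}}$, respectively. Let $Q_{\rm root}$ be the whole sphere. We require the squares $Q_w^+$ of the children of $v$, its \textbf{holes}, to be disjoint and interior to $Q_v$. The sphere is then the union of the \textbf{annuli} $A_v=\overline{Q_v^+\setminus Q_v}$ and the \textbf{pieces} $V_v=Q_v\setminus\bigcup_w{\rm int}\,Q_w^+$.

\begin{definition}\label{def:dec}
These data form a \textbf{decomposition} of a link $Y$ if the following hold.
\begin{enumerate}
\item[(D1)] For $r>0$, the set $Y\cap A_v$ consists of disjoint \textbf{strands} $\theta=\theta_i(r)$, defined on the whole range of $r$, with $|r\theta_i'|\lesssim1$. Each \textbf{sector} between consecutive strands has width $w(r)=r(\theta_{i+1}-\theta_i)\approx t^br^a$ for some $a,b\in\Q$. An annulus without strands counts as one sector, of width $r$.
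\item[(D2)] Let $\nu_v<\infty$ and $\rho=t^{\nu_v}$. Then $Y\cap V_v$ is a properly embedded $1$-manifold, with components lipeomorphic to $[0,\rho]$ or $K/\rho\Z$. Each surface obtained by cutting $V_v$ along $Y$ is of one of two kinds. Either it is thick of size $\rho$, and its arcs on $\partial V_v$ have length $\approx\rho$. Or it is a rectangle or ring of size $\rho\times t^q$, with $q>\nu_v$, whose long sides lie on $Y$ and whose short sides lie on $\partial V_v$.
\end{enumerate}
\end{definition}

A decomposition has a diagram, read off for small $t$. The circles are the $\partial Q_v^+$. The arc of a sector of width $t^br^a$ has label $q_\alpha(\nu)=a\nu+b$, and a face has label $\nu_v$ or $q$, according to its kind. Conditions (2) and (3) of Definition \ref{def:diagram} are clear. Condition (1) holds because the widths of the sectors add up to $r$.

\begin{proposition}\label{prop:exist}
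A link as in Lemma \ref{lem:position} has a decomposition.
\end{proposition}

\begin{proof}
Let $I$ be a real interval over which $Y$ lies. Choose a finite set $A\subset I$ which contains the endpoints of $I$ and the sets given by Lemma \ref{lem:prep} for all the differences $g=f_i-f_j$. Enlarge it so that, over each component of $I\setminus A$, two graphs are equal or disjoint, and each graph lies in $Y$ or misses $Y$. Put
$$P=\{(a,f_j(a)):a\in A,\ \text{all }j\}.$$

For $a\in A$, the set of $r>0$ where a given $g(a\pm r)$ is comparable to a given $m(a\pm r)$, with the constant of Lemma \ref{lem:prep}, is a finite union of intervals. Let $N$ consist of $0$, $\infty$ and the positive orders of the following elements: the endpoints of these intervals, the $b_k$, the differences of points of $A$, and the distances between points of $P$.

The vertices of level $\nu\in N$ are the classes of $P$ for the relation $\ord|p-p'|\ge\nu$, and the tree is given by inclusion. Choose $p_v$ in the class $v$. Give $Q_v$ and $Q_v^+$ the radii $C_vt^{\nu_v}$ and $c_vt^{\nu_{v^-}}$, with real $C_v$ large and $c_v$ small. Choose these constants generically, so that any two parallel lines containing sides of $V_v$ are at distance $\approx t^{\nu_v}$.

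\emph{Annuli.} Let $a$ be the abscissa of $p_v$. Consider a graph $f_j$ and the point $(a,f_j(a))\in P$. If this point is not in the class $v$, its distance from $p_v$ is at least $4c_vt^{\nu_{v^-}}$, and the graph misses even the double of $Q_v^+$. If it is in $v$, its distance from $p_v$ is at most $C_vt^{\nu_v}/4$. Then, for every $r$ in the range of $A_v$, the graph meets the square of radius $r$ in its two vertical sides, at distance at least $r/4$ from the corners.

No point of $A$ is at such a distance $r$ from $a$. Hence $Y\cap A_v$ consists of strands, and $|r\theta_i'|\lesssim1$. A sector containing a horizontal side has width $\approx r$. Any other sector has width $\approx|g(a\pm r)|$ for one of the differences $g$. By the choice of $N$, this is comparable to one and the same $m(a\pm r)$ on the whole range, and each factor of $m$ is comparable to a power of $r$ or to a constant. This proves (D1).

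\emph{Pieces.} Let $\rho=t^{\nu_v}\neq0$. If $v$ is the root, first cut off the exterior of a large real square, which is a thick disc far from $Y$. If $(x,f_j(x))\in V_v$, then $\dist(x,A)\gtrsim\rho$. Otherwise this point would be close, on the scale $\rho$, to a point $(a,f_j(a))$ of $P$, and would lie inside a hole. By the previous step, the graphs stay at distance $\gtrsim\rho$ from the horizontal sides of $V_v$.

Cut $V_v$ along $Y$ and along the vertical lines containing its vertical sides. We obtain bands
$$\{x\in J,\ \varphi(x)\le y\le\psi(x)\},$$
where $J$ has length $\approx\rho$ and $\varphi,\psi$ are Lipschitz. If one of $\varphi,\psi$ is a side of a square, then $\psi-\varphi\approx\rho$. If both lie in $Y$, every $m$ varies by a bounded factor on $J$, so $\psi-\varphi$ is comparable to a constant. By Lemma \ref{lem:glue}(a), each band is a rectangle of size $\rho\times w$, with $w\approx\rho$ or $w\ll\rho$.

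Corners of squares are at distance $\gtrsim\rho$ from $Y$ and from each other. So a short side of a band with $w\ll\rho$ either lies on $\partial V_v$ or is a whole short side of another such band. The other bands are glued to each other along segments of length $\approx\rho$, and meet $\partial V_v$ in such segments. Now (D2) follows from Lemma \ref{lem:glue}(b),(c).
\end{proof}

\subsection{Models}

\begin{proposition}\label{prop:same}
If the links of $X$ and $X'$ have decompositions with isomorphic diagrams, then $X$ and $X'$ are strongly equivalent.
\end{proposition}

\begin{proof}
We construct a lipeomorphism of the sphere, following the given isomorphism.

On an annulus, map the range of $r$ affinely onto the range of $r'$. The endpoints of the two ranges are comparable, so $dr'/dr\approx1$ and $r'\approx r$. Send strands to the corresponding strands, and extend affinely in $\theta$ on each sector. If there are no strands, preserve $\theta$. Corresponding widths are comparable, so the computation of Lemma \ref{lem:glue}(a), for the metric $dr^2+r^2d\theta^2$, shows that this is a lipeomorphism.

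The map is now defined on the boundary of each piece of finite level. In each bundle, choose a lipeomorphism of the first edge onto its counterpart, in the direction prescribed by the isomorphism. By Lemma \ref{lem:glue}(b) it extends across the adjacent thin face, in agreement with the maps already given on the short sides. This defines the map on the second edge, and we continue. No conflict arises, since bundles do not close up.

The map is now defined on the boundary of every thick face, and it extends by Lemma \ref{lem:glue}(c). We conclude by Lemma \ref{lem:sweep}.
\end{proof}

\begin{proposition}\label{prop:model}
Every diagram is the diagram of a decomposition of the link of some surface.
\end{proposition}

\begin{proof}
For each region $v$ of finite level choose a real domain $\Delta_v$ homeomorphic to it. This is the square $[-1,1]^2$, or the sphere in the case of the root, with some square holes. Starting from the root, put $V_v=p_v+t^{\nu_v}\Delta_v$, where $p_v$ is the centre of the corresponding hole of the parent. If $\nu_v=\infty$, put $V_v=\{p_v\}$, and include $p_v$ in $Y$ unless $Y$ misses that region.

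Suppose that the circle of $v$ has $k\ge1$ crossings and arcs $\alpha_1,\dots,\alpha_k$ in positive order, with labels $a_i\nu+b_i$. Put $w_i=t^{b_i}r^{a_i}$, and define the strands in $A_v$ by
\begin{equation}\label{eq:strands}
\theta_0=0,\qquad\theta_i-\theta_{i-1}=\frac{w_i}{w_1+\dots+w_k}.
\end{equation}
Condition (1) of Definition \ref{def:diagram} gives $w_1+\dots+w_k\approx r$, so (D1) holds.

The strands prescribe points on $\partial\Delta_v$. By condition (2), two consecutive points have the same limit as $t\to0$ exactly when the arc between them is a side of a thin face. By (3), the limit points correspond to the extremities of the bundles. Collapse each bundle of the region to one curve. Draw these curves in $\Delta_v$ as disjoint real polygonal curves, with the limit points as endpoints, radial near the boundary, and avoiding $\infty$.

Choose disjoint real semialgebraic bi-Lipschitz tubular neighbourhoods of these curves, with coordinates $(x,y)$ in which the curve is $\{y=0\}$. Near an endpoint let $x$ and $y$ be affine functions of $r$ and $\theta$, respectively. Draw the edges of the bundle as graphs of affine functions of $x$ with the prescribed endpoints. The gap belonging to a thin face $F$ is $\approx t^{q_F-\nu_v}$ at both ends, hence everywhere. For a closed bundle use constant functions with these gaps.

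By Lemma \ref{lem:glue}(a), the thin faces are rectangles or rings of the required size, and the thick ones are lipeomorphic to the parts of $t^{\nu_v}\Delta_v$ cut out by the polygonal curves. So (D2) holds. The surface is the closure of $\{tu:u\in Y_t\}$.
\end{proof}

We call the surface just constructed a \textbf{model} of the diagram.

\subsection{Reduction}

An \textbf{end} of a diagram is a region, other than the root, bounded by a single circle. Disjoint chords of a disc are \textbf{parallel} if each complementary part is adjacent to at most two of them.

\begin{definition}\label{def:reduced}
An end is \textbf{removable} if it misses $Y$, or if $Y$ meets it in parallel chords and the following holds: $q_\alpha$ is the identity when the two endpoints of $\alpha$ lie on the same chord, and $q_\alpha$ is constant otherwise. At level $\infty$ there can be only one chord.

A region other than the root is \textbf{regular} if it is bounded by two circles, each of its edges joins one circle to the other, and the two arcs of each face have the same label.

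A diagram is \textbf{reduced} if it has no removable end and no regular region.
\end{definition}

A regular region can be collapsed to a single circle. Conversely, a circle separating the levels $\nu^-<\nu^+$ can be \textbf{subdivided} at any rational $\nu\in(\nu^-,\nu^+)$, by inserting a regular region of level $\nu$. A decomposition can be subdivided accordingly: declare the part $t^\nu\le r\le2t^\nu$ of the annulus to be a piece. Neither operation affects the removability of ends.

\begin{proposition}\label{prop:reduce}
Every surface is strongly equivalent to a model of a reduced diagram.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:position} and Proposition \ref{prop:exist}, we may assume that the link is decomposed. Let $v$ be a removable end, and put $\rho=t^{\nu_{v^-}}$.

Compare $(Q_v^+,Y\cap Q_v^+)$ with the same square crossed by horizontal chords passing through $Q_v$, with gaps $\approx t^{q_\alpha}$ given by the constant labels. The two have the same labelled diagram, so the proof of Proposition \ref{prop:same} gives a lipeomorphism between them. Hence $Y$ cuts $Q_v^+$ into rectangles of sizes $\rho\times t^{q_\alpha}$ and at most two thick discs of size $\rho$. They are attached to thin faces of $V_{v^-}$ of the same size and to thick faces, respectively. By Lemma \ref{lem:glue}(b),(c), filling the hole $Q_v^+$ preserves (D2). So we may delete $v$.

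After finitely many steps we reach a decomposition whose diagram $\D_1$ has no removable end. Collapsing its regular regions gives a reduced diagram $\D$. A model of $\D$, suitably subdivided, has diagram $\D_1$, and Proposition \ref{prop:same} applies.
\end{proof}

\section{Classification of semialgebraic surface germs}

It remains to prove that the reduced diagram is an invariant. A bi-Lipschitz homeomorphism need not preserve spheres or semialgebraic arcs, so we now work in $\R^3$ itself.

Write points as $x=tu$, or $(t,u)$. In this section distances and balls refer to the metric
$$|dx|^2/|x|^2=dt^2/t^2+du^2.$$
An ambient equivalence $H$ is bi-Lipschitz for this metric, and $t\circ H\approx t$. All statements concern small $t$.

\subsection{The laminar scale}

\begin{definition}
A ball $B$ is \textbf{$L$-laminar} for $X$ if there are an $L$-bi-Lipschitz embedding $\Phi\colon B\to\R^3$ and a finite set $Z\subset\R$ such that $\Phi(X\cap B)=\Phi(B)\cap(\R^2\times Z)$.
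\end{definition}

Let $X$ be a model. Define $\omega(t,u)$ to be $r$ in the interior of the annuli and $t^{\nu_v}$ on the piece $V_v$. If the root is the only region, then $\omega=1$. Otherwise
\begin{equation}\label{eq:omega}
\omega(t,u)\approx\min_{v\text{ an end}}\bigl(\dist(u,p_v(t))+t^{\nu_v}\bigr).
\end{equation}
The right-hand side is Lipschitz, since $t\,p_v'(t)$ is bounded. Put
$$\delta(x)=\min\{\dist(x,X),\omega(x)\}.$$

\begin{lemma}\label{lem:laminar}
There are $c,L>0$ such that $B(x,c\,\omega(x))$ is $L$-laminar whenever $\omega(x)>0$. Moreover, the maximum of $\delta$ over the cross-section of a sector at radius $r$ is comparable to the width $w(r)$. Its maximum over the part of a face $F$ in the piece $V_v$, for fixed $t$, is $\approx t^{q_F}$.
\end{lemma}

\begin{proof}
For small $c$, the ball either misses $X$, or lies in one of the tubular neighbourhoods of Proposition \ref{prop:model}, or lies in an annulus enlarged by the adjacent radial collars. In the second case use the coordinates $(\log t,t_0^{\nu_v}x,t_0^{\nu_v}y)$, and in the third use $(\log t,r,r_0\theta)$. Here $t_0$ and $r_0$ are the values at the centre of the ball.

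These coordinates are uniformly bi-Lipschitz, because the $t\,p_v'$ are bounded. By \eqref{eq:strands} and the construction of the edges, $X$ is a union of disjoint uniformly Lipschitz graphs over the first two coordinates, and each gap varies by a bounded factor on the ball. Lemma \ref{lem:glue}(a) turns the graphs into parallel planes. The distance to a Lipschitz graph is comparable to the vertical distance, which gives the assertions on $\delta$.
\end{proof}

\begin{lemma}\label{lem:obstruction}
Let $X$ be a model of a reduced diagram. For each $L$ there is $C$ such that, for small $t(x)$, every $L$-laminar ball $B(x,s)$ with $s\le1$ satisfies $s\le C\omega(x)$.
\end{lemma}

\begin{proof}
Balls contained in an $L$-laminar ball are $L$-laminar. By \eqref{eq:omega}, it is enough to take an end $v$ and the point $x=(t,p_v(t))$. We suppose that the assertion fails there, and show that $v$ is removable. Constants in $\lesssim_L$ depend only on $L$ and the model.

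If $B(x,s)$ is $L$-laminar, then $\Phi(B(x,s))$ contains the Euclidean ball of radius $s/L$ about $\Phi(x)$, by invariance of domain. Taking the preimage of a cube, we get a set $W$ with
$$B(x,s/(2L^2))\subset W\subset B(x,s).$$
The components of $X\cap W$ are \emph{sheets}, corresponding to horizontal squares, and those of $W\setminus X$ are \emph{slabs}.

\emph{Finite level.} Put $\rho=t^{\nu_v}$. Fix a large constant $C'$, and let $E$ be the square of radius $C'\rho$ about $p_v(t)$ in the slice $\{t\}\times\Sp$. By assumption there are arbitrarily small $t$ for which $E\subset W\subset U$, where
$$U=\{(t',u):t/2<t'<2t,\ r<C''t'^{\,\nu_v}\}$$
and $C''$ is a constant. For small $t$, the pair $(U,X\cap U)$ is the product of an interval with the open disc of the region $v$ and its edges.

A closed edge would be a loop in $E$ which contracts in a sheet but not in $X\cap U$. So all edges are chords. Distinct chords lie in distinct sheets, because they lie in distinct components of $X\cap U$. A face lies in one slab, and a slab touches at most two sheets. So the chords are parallel.

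Consider a sector of $A_v$, with arc $\alpha$ and width $w(r)\approx t^br^a$. At radius $r\le C'\rho$ its two strands give two points of $E$ at distance $\lesssim w(r)$.

Suppose that the strands belong to the same chord, and take $r=C'\rho$. The two points lie in the same sheet, so they are joined in $X$ by a path of length $\lesssim_Lw(r)$. Such a path has to leave the zone between the radii $r/2$ and $2r$, where the strands lie in different components of $X$. Hence $r\lesssim_Lw(r)$. If $q_\alpha$ is not the identity, condition (1) of Definition \ref{def:diagram} shows that either $q_\alpha(\nu_v)>\nu_v$, or $q_\alpha(\nu_v)=\nu_v$ and $a<1$. In both cases $w(r)/r$ is as small as we like for large $C'$ and small $t$. So $q_\alpha$ is the identity.

Suppose that the strands belong to different chords. Their sheets bound the slab containing the sector; let $d$ be its thickness. For all $r$ between the inner radius of $A_v$ and $C'\rho$ we have $d\lesssim_Lw(r)$, since the two points lie on different sheets. We also have $w(r)\lesssim_Ld$, since by Lemma \ref{lem:laminar} the sector contains a point at distance $\gtrsim w(r)$ from $X$. Thus $w$ varies on this range by a factor independent of $C'$. For large $C'$ this forces $a=0$. Therefore $v$ is removable.

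\emph{Level $\infty$.} Here $\omega(x)=0$, and we suppose that some ball about $x$ is $L$-laminar. If $x\notin X$, the end misses $Y$. Otherwise $X$ is a topological surface near $x$, so there are exactly two strands. Close to $x$ they lie in the same sheet. As above, $r\lesssim_Lw(r)$ for both sectors and all sufficiently small $r$. For small $t$ this is possible only if both labels are the identity. Again $v$ is removable.
\end{proof}

\subsection{The ambient Lipschitz code}

\begin{proposition}\label{prop:invariance}
If models $X,X'$ of reduced diagrams $\D,\D'$ are ambient equivalent, then $\D$ and $\D'$ are isomorphic.
\end{proposition}

\begin{proof}
Let $H$ be an ambient equivalence. By Lemma \ref{lem:laminar}, a ball about $H(x)$ of radius $\approx\omega'(H(x))$ is laminar for $X'$. Composing with $H$, we see that a ball about $x$ of comparable radius is laminar for $X$, with a uniform constant. Lemma \ref{lem:obstruction} gives $\omega'(H(x))\lesssim\omega(x)$. By symmetry,
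\begin{equation}\label{eq:scale}
\omega'\circ H\approx\omega,\qquad\delta'\circ H\approx\delta.
\end{equation}

Let $0=\nu_0<\dots<\nu_m$ be the finite levels occurring in $\D$ or $\D'$, and let $\nu_{m+1}=\infty$. Subdivide both diagrams so that every circle separates two consecutive $\nu_j$. It suffices to find an isomorphism of the subdivided diagrams, since collapsing their regular regions gives back $\D$ and $\D'$.

\emph{Step 1: incidences.} For an interval $I=[\mu,\mu']\subset[0,\infty]$, with finite endpoints rational, consider the germ
$$M_I=\{t^{\mu'}\le\omega\le t^{\mu}\}.$$
By Hardt's triviality theorem, $(M_I,X\cap M_I)$ is the product of an interval with its slice at small $t$. We use two kinds of intervals.
\begin{itemize}
\item If $I\subset(\nu_j,\nu_{j+1})$, the components of $M_I$, $M_I\cap X$ and $M_I\setminus X$ correspond to the circles between these levels, their crossings and their arcs.
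\item If $I$ is a neighbourhood of $\nu_j$ in $[0,\infty]$ containing no other level, they correspond to the regions of level $\nu_j$ and, for $j\le m$, to their edges and faces.
\end{itemize}
Enlarging $I$ within its kind does not change these sets of components. The inclusion of an interval of the first kind in one of the second gives the incidences circle--region, crossing--edge and arc--face.

By \eqref{eq:scale}, $H(M_I)\subset M'_{I'}$ whenever $I$ is interior to $I'$ in $[0,\infty]$, and likewise for $H^{-1}$. Hence $H$ and $H^{-1}$ induce mutually inverse bijections of circles, crossings, arcs, regions, edges and faces. These preserve the levels and the incidences just listed, as well as the circle or region containing each object. As $H$ is continuous, they also preserve the adjacency of crossings to arcs and of edges to faces.

\emph{Step 2: cyclic orders.} Orient each circle as the boundary of the disc not containing the root. Let $\lambda$ be the positive loop $r=t^\mu$ in one slice of the corresponding annulus, with $\mu$ between the two adjacent levels. It bounds a disc whose intersection number with the axis $t\mapsto(t,p_v(t))$ is $1$.

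By \eqref{eq:scale}, the image of this disc lies in a horn $\{r\le t^{\mu-\eta}\}$ about the corresponding axis for $X'$, for any small $\eta>0$. The image of the axis issues from $0$ inside the thinner horn $\{r\le t^{\mu+\eta}\}$, which misses $H(\lambda)$, and it is properly homotopic to the axis of that horn. Since $H$ preserves orientation, $H(\lambda)$ has winding number $1$ about this axis.

Now $H(\lambda)$ meets each strand of $X'$ exactly once, passing from one sector to the next as $\lambda$ does. So it runs through the sectors in positive order. Thus our bijections preserve the cyclic order of the crossings and arcs on every circle.

\emph{Step 3: the homeomorphism.} The boundary curves of the faces of a region are of three types: circles without crossings, sides of closed edges, and cycles of arcs and edges. Such a cycle is traced by following an arc in the boundary orientation of the region, then the edge starting at its last point, then the arc starting at the other end of this edge, and so on. A closed edge is adjacent to two distinct faces. So the data of Steps 1 and 2 determine the oriented boundary curves and the face to which each belongs.

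We can therefore realize our bijections by a homeomorphism of the union of the circles and edges which preserves these oriented curves. It extends over the faces, which are connected planar surfaces. It extends by coning over the regions of level $\infty$, all of which meet $Y$ because the diagrams have no removable end.

\emph{Step 4: labels.} Let $G$ be a component of $M_I\setminus X$. By Lemma \ref{lem:laminar}, the maximum of $\delta$ on its slice is $\approx t^{e(G)}$ for some exponent $e(G)$. If $G$ corresponds to an arc $\alpha$ and $I$ shrinks to a point $\nu$, then $e(G)\to q_\alpha(\nu)$. If $G$ corresponds to a face $F$ and $I$ shrinks to its level, then $e(G)\to q_F$, by condition (2) of Definition \ref{def:diagram}.

If $H(G)\subset G'$, then \eqref{eq:scale} and $t\circ H\approx t$ give $e(G')\le e(G)$. In the limit, each label of $\D'$ is at most the corresponding label of $\D$. By symmetry they are equal.
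\end{proof}

\begin{definition}\label{def:code}
The \textbf{ambient Lipschitz code} of a surface $X$ is the isomorphism class of a reduced diagram whose model is strongly equivalent to $X$. It exists by Proposition \ref{prop:reduce} and is unique by Proposition \ref{prop:invariance}.
\end{definition}

\begin{example}
In this list, the faces not mentioned are thick, and the arcs not mentioned have the identity as label.
\begin{enumerate}
\item[a)] A plane: one closed edge and no circles.
\item[b)] The horn $x^2+y^2=z^{2\beta}$, $z\ge0$, with $\beta>1$: one circle without crossings, enclosing an end of level $\beta-1$ with one closed edge.
\item[c)] The tangent sheets $z(z-x^2-y^2)=0$: two closed edges bounding a thin face with label $1$, and no circles.
\item[d)] The sheets $z(z-x^2-y^4)=0$: two ends of level $1$, each with two chords bounding a thin face with label $3$. The root has two thin faces with label $1$, whose arcs have label $2\nu+1$.
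\item[e)] The cuspidal edge $z^2=x^3$: two ends of level $\infty$, each with two crossings. They are joined by a thin face with label $1/2$, whose arcs have label $(3\nu+1)/2$.
\end{enumerate}
\end{example}

\begin{theorem}\label{thm:main}
Let $X,X'\subset\R^3$ be germs at $0$ of closed semialgebraic sets of dimension at most $2$. The following are equivalent:
\begin{enumerate}
\item $X$ and $X'$ are ambient equivalent;
\item $X$ and $X'$ are ambient equivalent by a semialgebraic map preserving the distance to $0$;
\item $X$ and $X'$ have the same ambient Lipschitz code.
\end{enumerate}
Moreover, every reduced diagram is the code of such a germ.
\end{theorem}

\begin{proof}
Clearly (2) implies (1). By Proposition \ref{prop:reduce}, we may replace $X$ and $X'$ by models of their codes. Then (1) implies (3) by Proposition \ref{prop:invariance}, and (3) implies (2) by Proposition \ref{prop:same}. The last assertion is Proposition \ref{prop:model}.
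\end{proof}

\begin{remark}
If $H$ is allowed to reverse orientation, the codes are to be compared up to reflection.
\end{remark}

We end with some consequences.

\begin{corollary}
Ambient equivalence of surface germs in $\R^3$ defined with real algebraic coefficients is decidable.
\end{corollary}

\begin{proof}
Enumerate the reduced diagrams, with models defined over the real algebraic numbers. For $n=1,2,\dots$, use the Tarski--Seidenberg algorithm to test whether $X$ is strongly equivalent to one of the first $n$ models by an $n$-bi-Lipschitz map of semialgebraic complexity at most $n$. The search stops by Proposition \ref{prop:reduce}, and it yields the code. Two codes are compared by means of their labels and the finite data of Steps 1 and 2 above.
\end{proof}

\begin{corollary}
A surface is ambient equivalent to a semialgebraic cone if and only if its code has no thin face and no level other than $0$ and $\infty$.
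\end{corollary}

\begin{proof}
The link of a cone does not depend on $t$. So Lemma \ref{lem:position} and Proposition \ref{prop:exist} can be applied with real data, and they give only the levels $0,\infty$ and thick faces. Reduction preserves this property. Conversely, in such a diagram $q_\alpha(0)=0$ for all arcs. The link of its model does not depend on $t$, so the model is a cone.
\end{proof}

The next statement extends the classification of \cite{BM} to non-isolated singularities.

\begin{corollary}
In the code of an LNE surface, all faces are thick and all arcs have the identity as label. Hence LNE surfaces in $\R^3$ are classified by the link, the circles and the levels of their codes.
\end{corollary}

\begin{proof}
Otherwise the model contains two points at distance $\ll\omega$ on different planes of a laminar ball of radius $\approx\omega$. A path joining them in $X$ must leave this ball, so $X$ is not LNE.
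\end{proof}

Finally, let $\iota(x)=x/|x|^2$. As in \cite{S}, inversion transfers the classification to infinity.

\begin{corollary}
Let $X,X'\subset\R^3$ be closed semialgebraic sets of dimension at most $2$. There is an orientation preserving bi-Lipschitz homeomorphism between two neighbourhoods of infinity carrying $X$ onto $X'$ if and only if the germs at $0$ of $\iota(X\setminus\{0\})\cup\{0\}$ and $\iota(X'\setminus\{0\})\cup\{0\}$ have the same code. In that case the homeomorphism can be taken semialgebraic.
\end{corollary}

\begin{proof}
Near $0$, and also near infinity, a homeomorphism $H$ is bi-Lipschitz exactly when $|H(x)|\approx|x|$ and $H$ is bi-Lipschitz for the metric $|dx|^2/|x|^2$. The inversion is an isometry of this metric. So we may conjugate by $\iota$ and apply Theorem \ref{thm:main}.
\end{proof}

\end{document}
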